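# Super-Polynomial Gains in Distributed Differential Privacy Require Oblivious Transfer

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider two parties that hold different attributes of $n$ records, drawn independently from an unknown distribution. They wish to analyze this distribution while keeping each party's attributes differentially private from the other. Given oblivious transfer (OT), they can run any private algorithm available to a trusted curator. The necessity of OT was known only for specific functions, essentially XOR and the inner product.

We prove a converse for *all* statistical tasks. Unless infinitely-often OT exists, every computationally private two-party protocol can be simulated, on every distribution, by an information-theoretically private protocol whose sample size is polynomial in $n$ and in the record and output lengths. The number of rounds is unrestricted. The gap between the two notions of privacy can be exponential when OT exists, so OT is what accounts for every super-polynomial gap.

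We also prove the corresponding theorem for many parties, each holding one record and trusting no one. Unless infinitely-often OT exists, their protocols are polynomially equivalent to statistical queries, and hence to the local model. In particular, OT is necessary for privately learning parities, and for privately counting with error $o(\sqrt n)$.

## 1 Introduction

Differential privacy (DP) is usually studied under the assumption that a trusted curator sees all the data. Parties that do not trust one another have two alternatives. They can use an information-theoretically private protocol and lose accuracy [BNO08, MMPRTV10]. Or they can settle for computational differential privacy (CDP) [MPRV09] and use oblivious transfer to emulate the curator [GMW87, DKMMN06].

Vadhan [Vad17, Open Problem 10.3] asked for the minimal assumption under which the second alternative beats the first. So far, OT has been shown necessary one function at a time. Haitner, Mazor, Shaltiel and Silbak [HMSS19] showed it for XOR and for functions that contain XOR. Haitner, Mazor, Silbak, Tsfadia and Yan [HMSTY25] showed it for the inner product. Both papers leave a general characterization open.

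In this paper we give such a characterization for statistical tasks, up to polynomial factors in the sample size.

### 1.1 Our Results

A *statistical task* is a family of distributions over records, together with a set of valid outputs for each distribution. An algorithm solves the task if, given independent samples from any distribution in the family, it is likely to produce a valid output. Estimation, hypothesis testing and learning are all of this form.

We write *io-OT* for a semi-honest OT protocol that is correct and secure for infinitely many values of the security parameter.

#### 1.1.1 The Two-Party Setting

Here a record is a pair $(x,y)$, whose two parts may be arbitrarily correlated. Party $\mathsf A$ holds the first part of every record, and party $\mathsf B$ holds the second. The following theorem is restated as Theorem 5.2.

**Theorem 1.1** (Two parties, informal). *Assume io-OT does not exist. Let $\Pi$ be a two-party $\epsilon$-CDP protocol on $n$ records of $d$ bits, with $b$ bits of output. For all $\gamma,\epsilon'\in(0,1]$ there is an information-theoretically $\epsilon'$-DP protocol on*
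$$\operatorname{poly}(n,d,b,e^{\epsilon},1/\gamma,1/\epsilon')$$
*records that solves every statistical task solved by $\Pi$, with success probability smaller by at most $\gamma$.*

The polynomial does not depend on the task or on the number of rounds of $\Pi$.

**An exponential gap.** The assumption in Theorem 1.1 is needed. Let $x,y\in\{0,1\}^d$ be uniform subject to $s\cdot x=s\cdot y \pmod 2$, for an unknown $s\neq0$. The *hidden relation* task is to find $s$. A curator solves it privately with $O(d/\epsilon)$ records.

**Corollary 1.2** (Hidden relation, informal). *For constant $\epsilon$, solving the hidden relation task with information-theoretic privacy takes $\Omega(2^{d/2})$ records. Solving it with computational privacy and $o(2^{d/2})$ records implies io-OT.*

**A normal form for two-party privacy.** The protocol of Theorem 1.1 repeats one simple step on fresh records: one party sends a noisy bit per record, and the other runs the exponential mechanism. Our simulation applies unconditionally to information-theoretically private protocols. So this step captures all of interactive two-party DP for statistical tasks, up to polynomial factors.

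#### 1.1.2 The Many-Party Setting

Here each of $n$ parties holds one record, which must stay private from the coalition of all the others. The parties may use private channels. The following theorem is restated as Theorem 6.1.

**Theorem 1.3** (Many parties, informal). *Assume io-OT does not exist. Every statistical task solved by an $n$-party $\epsilon$-CDP protocol on $d$-bit records is solved, with success probability smaller by at most $\gamma$, by a statistical query algorithm of complexity $\operatorname{poly}(n,d,e^\epsilon,1/\gamma)$. It is therefore solved in the local model by polynomially many parties.*

For some tasks we obtain sharp thresholds.

**Corollary 1.4** (informal). *For constant $\epsilon$, each of the following implies io-OT.*

1. *Learning $d$-bit parities with $o(2^{d/2})$ parties.*
2. *Counting with root-mean-square error $o(\sqrt{n/k})$ and privacy against any $n-k$ parties, where $k\le n/2$.*
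3. *Computing any function of one bit per party more accurately, by any constant, than randomized response allows.*

The bound in the second item is attained by secure summation with locally added noise. For $n=2$, the third item covers the AND function, which was left open in [HMSS19].

#### 1.1.3 Product Mechanisms

Both theorems go through one structural statement. In an information-theoretically private protocol, the probability of a transcript is a product of factors, one per party, and each factor changes little when one record changes. We call an input-output behavior *$\epsilon$-product* if it has such a factorization, whether or not a protocol generates it.

**Theorem 1.5** (Structure, informal). *Unless io-OT exists, the input-output behavior of every $\epsilon$-CDP protocol is $\epsilon$-product in the limit. This holds for any number of parties, with no loss in $\epsilon$.*

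**Scope.** We fix the task, including $n$ and $d$, and let the security parameter grow. A protocol that takes $n$, $d$ and the security parameter as separate inputs gives such a protocol for every $n$ and $d$. Our results do not cover protocols whose privacy holds only when $n$ grows with the security parameter, as allowed in [HMST22, HMSTY25]. We obtain io-OT, whereas [HMSS19, HMSTY25] obtain standard OT. Finally, the simulating protocols are efficient in samples but need not be efficient in time.

### 1.2 Related Work

**Minimal assumptions for distributed privacy.** Goyal et al. [GKMPS16] showed that optimally accurate private XOR implies OT. Any nontrivial accuracy for XOR implies infinitely-often key agreement [HNOSS18], and [HMSS19] obtained OT whenever the accuracy exceeds the trivial one by a large constant factor. For the inner product, error $o(\sqrt n)$ implies key agreement [HMST22] and error $O(n^{1/6})$ implies OT [HMSTY25]. Black-box separations from random oracles and from key agreement appear in [HOZ16, KMS14, ACLT23].

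**Information-theoretic privacy.** McGregor et al. [MMPRTV10] used the product structure of transcripts to prove two-party lower bounds. Lower bounds for counting are due to [BNO08, CSS12], and the optimality of randomized response for one-bit inputs is due to [KOV15]. Kasiviswanathan et al. [KLNRS11] related the local model to statistical queries. Fully interactive local protocols can be exponentially stronger than sequential ones [JMR20], so the dependence on $d$ in Theorem 1.3 cannot be dropped. Factorizations that need not come from a protocol were studied in communication complexity by Prabhakaran and Prabhakaran [PP16], who call them *pseudotranscripts*.

**Sources of our techniques.** Lemma 4.2 is a computational form of the fact that a correlation is useless for OT only if its two sides are independent given their common information (see [WW05]). Its proof combines the repetition protocol of [HMSS19], erasures in the manner of [CK88], and the amplification theorem of [Wul07]. Our limit experiment plays the role of the forecasters of [HNOSS18].

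Conditioning on a prefix of one input and a suffix of the other comes from [BBCR10]. Our uses of multiplicative weights follow [HR10, TTV09, Fel17]. The main new information-theoretic ingredient is Lemma 5.3.

### Paper Organization

Section 2 outlines the proofs, and Section 3 gives definitions and the known results we use. Section 4 proves the structure theorem. Sections 5 and 6 treat the two-party and many-party settings. Two elementary facts are proved in the appendix.

## 2 Our Technique

### 2.1 From Computational Privacy to Product Mechanisms

In an information-theoretic protocol, a party can compute from the transcript what the others know about its input. With OT this fails: the sender does not know which bit was received. We show that this is the only way it can fail.

We pass to a limit in which the efficiently computable functions of each view form a $\sigma$-algebra. Let $f$ be a function of $\mathsf A$'s view, and let $g$ be $\mathsf B$'s best efficient estimate of it. If $\mathsf A$ cannot compute $g$, then the correlation of $f$ and $g$ strictly exceeds the product of the two parties' abilities to predict each other's value. Multiplying independent copies makes this gap as large as we like, and a repetition protocol turns it into OT.

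So without OT, every party knows the others' posterior on its input. Given all these posteriors the inputs are independent, and the list of posteriors serves as a transcript.

### 2.2 From Product Mechanisms to Protocols

A product mechanism does not tell the parties what messages to send. Instead, they learn a public hypothesis $H$ on which the mechanism behaves as it does on the true distribution $D$, and then run the mechanism on synthetic data from $H$. For this they need a private test that detects whether $H$ is still inadequate.

The natural attempt replaces the records of $H$ by records of $D$ one at a time. Some step then distinguishes $D$ from $H$ by a function $\varphi(x)\psi(y)$. But both $\varphi$ and $\psi$ depend on the records already replaced, and so on $D$. The parties cannot privately search over such pairs; this is why the hidden relation task is hard.

We show that one of the two functions can always be sampled from $H$ alone. We track only the probability that each pseudotranscript *loses* in passing from $H$ to $D$. A loss is never larger than the corresponding weight under $H$, so every error term is weighted by a quantity that depends only on $H$. Since both distributions have total mass one, bounding the losses bounds the statistical distance.

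Once $\varphi$ is public, $\mathsf A$ can send noisy values of $\varphi(x)$, and $\mathsf B$ can search for $\psi$ privately on its own.

## 3 Preliminaries

### 3.1 Notation

We write $\operatorname{SD}$ for statistical distance and $r_+$ for $\max(r,0)$. For functions on a finite set, $\langle f,g\rangle=\sum_u f(u)g(u)$. Thus $\langle D,w\rangle$ is the expectation of $w$ under a distribution $D$.

We view a distribution on $\mathcal X\times\mathcal Y$ as a matrix, and write $(\varphi\otimes\psi)(x,y)=\varphi(x)\psi(y)$. For a positive function $f$ we let $\bar f=f/\max f$. Throughout, $|\mathcal X|,|\mathcal Y|\ge2$.

### 3.2 Protocols and Differential Privacy

There are $m\geq2$ parties. Party $i$ has an input in a finite set $\mathcal U_i$, which carries a connected, symmetric *neighbor* relation. Let $\mathcal U=\prod_i\mathcal U_i$. All parties output the same value $Z$, in a finite set $\mathcal Z$. These sets do not depend on the security parameter $\kappa$.

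We write $V_S$ for the joint view of a set $S$ of parties, and $V_{-i}$ for the joint view of all parties but $i$. Adversaries are semi-honest, and PPT algorithms are uniform.

**Definition 3.1** (Privacy). A PPT protocol is *$\epsilon$-CDP on an infinite set $I\subseteq\mathbb N$* if the following holds. For every $i$, all $u,u'\in\mathcal U$ that differ only in coordinate $i$ and are neighbors there, and every PPT $\mathsf D$,
$$\Pr[\mathsf D(1^\kappa,V_{-i}(u))=1]\le e^\epsilon\Pr[\mathsf D(1^\kappa,V_{-i}(u'))=1]+o(1)$$
as $\kappa\to\infty$ in $I$. A protocol with no security parameter and no bound on its running time is *$\epsilon$-DP* if this holds for every $\mathsf D$, with no additive term.

The usual definition of CDP [MPRV09] implies ours with $I=\mathbb N$. We consider two settings.

- **Two parties.** The input sets are $\mathcal X^n$ and $\mathcal Y^n$, and neighbors differ in one coordinate. Running on $D$ means that the pairs $(x_j,y_j)$ are independent samples from $D$.
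- **Many parties.** There are $n$ parties with inputs in $\mathcal X$, and any two inputs are neighbors. Running on $D$ means that the inputs are independent samples from $D$.

A CDP protocol *solves a task with probability $p$* if, on every distribution of the task, its output is valid with probability at least $p-o(1)$ on $I$.

### 3.3 Product Mechanisms

A *mechanism* $M$ assigns a distribution $M(u)$ on $\mathcal Z$ to every $u\in\mathcal U$. A protocol $\Pi$ induces a mechanism $M_\kappa$ for every $\kappa$. A *limit* of $\Pi$ is a limit point of $(M_\kappa)_{\kappa\in I}$. Limits exist by compactness, and they solve every task that $\Pi$ solves, with the same probability.

**Definition 3.2** (Product mechanism). A mechanism $M$ is *$\epsilon$-product* if there are a finite set $\mathcal T$, labels $z_t\in\mathcal Z$, and positive functions $a_{t,i}$ on $\mathcal U_i$, such that
$$M(u)(z)=\sum_{t:\,z_t=z}\ \prod_i a_{t,i}(u_i),$$
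and $a_{t,i}(v)\le e^\epsilon a_{t,i}(v')$ for all neighbors $v,v'$. We call $t$ a *pseudotranscript*.

By Carathéodory's theorem, applied to each $z$, we may assume $|\mathcal T|\le|\mathcal Z||\mathcal U|$. For each $u$, the numbers $\prod_i a_{t,i}(u_i)$ form a distribution on $\mathcal T$. In either setting, $p_D$ denotes the distribution of $t$ when the records are drawn from $D$.

Every $\epsilon$-DP protocol induces an $\epsilon$-product mechanism, with $t$ the transcript [MMPRTV10].

### 3.4 Oblivious Transfer

**Definition 3.3** (Weak OT). Consider a no-input PPT protocol in which $\mathsf A$ outputs bits $(s_0,s_1)$ and $\mathsf B$ outputs bits $(c,s)$. It is a *$\gamma$-weak OT on $I$* if the following hold for every PPT predictor and all large enough $\kappa\in I$.

- $\Pr[s\ne s_c]\le\gamma$.
- Given $\mathsf A$'s view, the predictor guesses $c$ with probability at most $\frac12+\gamma$.
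- Given $\mathsf B$'s view, the predictor guesses $s_{1-c}$ with probability at most $\frac12+\gamma$.

**Theorem 3.4** ([Wul07]). *There is a constant $\gamma_0\in(0,1)$ such that a $\gamma_0$-weak OT on $I$ yields a semi-honest OT on $I$.*

The reduction of [Wul07] treats each security parameter separately, so it applies to any infinite set. Its definition also tells the predictor whether $s=s_c$. This raises the success probability by at most $\Pr[s\neq s_c]$, and so affects only the value of $\gamma_0$.

### 3.5 Additional Tools

**Fact 3.5** (Exponential mechanism [MT07]). *Suppose each element of a finite set $\mathcal Q$ has a score that changes by at most $\sigma$ when one record changes. There is an $\epsilon$-DP algorithm that, with probability at least $1-\beta$, selects an element whose score is within $(2\sigma/\epsilon)\ln(|\mathcal Q|/\beta)$ of the maximum.*

For a distribution $H$ on $\Omega$ and a function $w:\Omega\to[-1,1]$, let $\operatorname{Upd}_\tau(H,w)$ be the distribution proportional to $He^{\tau w}$. The next two facts are proved in the appendix.

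**Fact 3.6** (Multiplicative weights). *Fix a distribution $D$ on $\Omega$, and start from the uniform $H$. Repeatedly replace $H$ by $\operatorname{Upd}_\tau(H,w)$ for some $w$ with $\langle D-H,w\rangle\ge\tau$. Then there are at most $2\ln|\Omega|/\tau^2$ steps.*

**Fact 3.7.** *Let $e\in\{\pm1\}$ and $R$ be jointly distributed, with $\mathbb E\big[\mathbb E[e\mid R]^2\big]\le\lambda<1$. Let $\mu_{\pm1}$ be the law of $R$ given $e=\pm1$. Then for all $\pi,\pi'\in\{\pm1\}^r$,*
$$\operatorname{SD}\Big(\bigotimes_j\mu_{\pi_j},\ \bigotimes_j\mu_{\pi'_j}\Big)\le\sqrt{2r\lambda}.$$

## 4 Private Protocols without Oblivious Transfer

The following is the formal version of Theorem 1.5.

**Theorem 4.1** (Structure). *If io-OT does not exist, then every limit of an $\epsilon$-CDP protocol is $\epsilon$-product.*

Conversely, OT on $I$ lets the parties securely evaluate any mechanism with rational probabilities, up to negligible error [GMW87]. The resulting protocol is $\epsilon$-CDP on $I$ whenever the mechanism is $\epsilon$-DP in the curator model. So such a mechanism, if it is not $\epsilon$-product, is the limit of an $\epsilon$-CDP protocol *if and only if* io-OT exists.

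### 4.1 The Limit Experiment

Let $\Pi$ be $\epsilon$-CDP on $I$, and let $M$ be a limit of $\Pi$. Shrink $I$ so that $M_\kappa\to M$.

In the $\kappa$-th experiment we run $\Pi(1^\kappa)$ on independent uniform inputs $U_1,\dots,U_m$, and draw an independent infinite random tape $\omega$. An *observation* of $S\subseteq[m]$ is a deterministic algorithm that is given $(1^\kappa,V_S,\omega)$ and outputs a bit in time polynomial in $\kappa$.

There are countably many observations. By a diagonal argument we can shrink $I$ again, keeping it infinite, so that every finite tuple of observations converges in distribution. Kolmogorov's extension theorem then gives one probability space, the *limit experiment*, with a random bit for each observation and with these limit laws.

Let $\mathcal F_S$ be the completed $\sigma$-algebra generated by the observations of $S$. We abbreviate $\mathcal F_{\{i\}}$ to $\mathcal F_i$, and $\mathcal F_{[m]\setminus\{i\}}$ to $\mathcal F_{-i}$. Then $\mathcal F_j\subseteq\mathcal F_{-i}$ for $j\ne i$. Both $U_i$ and $Z$ are $\mathcal F_i$-measurable, and the law of $Z$ given $U=u$ is $M(u)$.

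A *simple function* of $S$ is a function of finitely many observations of $S$, with dyadic rational values. A simple function $f$ has an efficiently computable counterpart $f_\kappa$ in each experiment, and the joint moments of these counterparts converge to those in the limit. Simple functions of $S$ are dense in $L^2(\mathcal F_S)$. In this section $\|\cdot\|$ is the $L^2$ norm.

**Lemma 4.2** (Unknown knowledge yields OT). *Suppose that for some $i$ and some $f\in L^2(\mathcal F_i)$, the function $\mathbb E[f\mid\mathcal F_{-i}]$ is not $\mathcal F_i$-measurable. Then there is an OT on $I$.*

The lemma is proved in Section 4.2. We first derive the theorem from it.

*Proof of Theorem 4.1.* Let $\nu_i(v)=\Pr[U_i=v\mid\mathcal F_{-i}]$, and let $v,v'$ be neighbors. For every event $E$ defined by an observation of $[m]\setminus\{i\}$, privacy gives
$$\Pr[E,\,U_i=v]\le e^\epsilon\Pr[E,\,U_i=v'].$$
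These events form an algebra that generates $\mathcal F_{-i}$, so the inequality extends to all of $\mathcal F_{-i}$. Hence $\nu_i(v)\le e^\epsilon\nu_i(v')$ almost surely.

By Lemma 4.2, each $\nu_j$ is also $\mathcal F_j$-measurable. Therefore $\mathcal G=\sigma(\nu_1,\dots,\nu_m,Z)$ is contained in $\mathcal F_{-i}$ for every $i$. The inputs $U_{<i}$ are also $\mathcal F_{-i}$-measurable, and $\nu_i$ is $\mathcal G$-measurable. It follows that $\Pr[U_i=v\mid\mathcal G,U_{<i}]=\nu_i(v)$. By the chain rule,
$$\frac{M(u)(z)}{|\mathcal U|}=\Pr[U=u,\,Z=z]=\mathbb E\Big[\mathbf 1_{Z=z}\prod_i\nu_i(u_i)\Big].$$

The product distributions whose factors obey the ratio constraints form a compact subset of $\mathbb R^{\mathcal U}$. Their entries are positive, since the neighbor relations are connected. The convex hull of this set is compact, so for each $z$ the expectation above is a finite nonnegative combination of such products. This is the form required by Definition 3.2. ∎

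### 4.2 From Unknown Knowledge to OT

Fix $i$ as in Lemma 4.2. Let $P$ and $Q$ denote conditional expectation given $\mathcal F_i$ and $\mathcal F_{-i}$, respectively.

**Claim 4.3** (Gap). *There are simple functions $f$ of $\{i\}$ and $g$ of $[m]\setminus\{i\}$, bounded by $1$ in absolute value, and a number $\lambda$, such that*
$$\max\big(\|Qf\|^2,\|Pg\|^2\big)<\lambda<\mathbb E[fg]<1.$$

*Proof.* Let $f_0$ be the function given by the lemma, and let $g_0=Qf_0$. Since $g_0$ is not $\mathcal F_i$-measurable, $\|Pg_0\|<\|g_0\|$. Thus
$$\mathbb E[f_0g_0]=\|g_0\|^2>\|Qf_0\|\,\|Pg_0\|.$$
By continuity, some simple $f,g$ satisfy $\mathbb E[fg]>\|Qf\|\,\|Pg\|$. Both norms are nonzero, because $\mathbb E[fg]=\mathbb E[(Qf)g]=\mathbb E[f(Pg)]$ is positive.

The inequality is preserved when $f$ and $g$ are multiplied by positive dyadic constants. Choose these so that $|f|,|g|\le1/2$, and so that the ratio of the two norms is close enough to $1$ that $\mathbb E[fg]$ exceeds the square of each. ∎

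In an *execution*, $\mathsf A$ plays party $i$ and $\mathsf B$ plays all other parties, on uniform inputs. Party $\mathsf A$ samples and sends the prefix of $\omega$ read by $f$ and $g$. Then $\mathsf A$ privately tosses $a\in\{\pm1\}$ with mean $f_\kappa$, and $\mathsf B$ privately tosses $b\in\{\pm1\}$ with mean $g_\kappa$.

A *trial* consists of $k$ independent executions. Let $A$ be the product of their $a$'s, let $B$ be the product of their $b$'s, and let $e=AB$. Then $\mathbb E[e]$ tends to $\alpha=\mathbb E[fg]^k$.

Set $\gamma=\gamma_0/3$ and $\ell=\lceil\ln(1/\gamma)/\alpha\rceil$. By Claim 4.3 we can fix $k$ so large that
$$8\ell\lambda^k\le8\big(1+\ln(1/\gamma)\big)\big(\lambda/\mathbb E[fg]\big)^k\le\gamma^2. \tag{1}$$

**Protocol 4.4** (Weak OT).

*Parameter:* number of attempts $r$.

*Operation:*

1. The parties perform $r$ attempts. An attempt has two blocks, numbered $0$ and $1$, of $2\ell$ trials each.
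2. For each block, $\mathsf A$ sends $(A_1A_j)_{j\le2\ell}$. From this, $\mathsf B$ learns the block's *pattern* $(e_1,\dots,e_{2\ell})$ up to a global sign. The block is *clear* if its pattern is $\pm(1^{2\ell})$, and *erased* if its pattern is $\pm(1^\ell,(-1)^\ell)$.
3. $\mathsf B$ announces the first attempt that has one clear block and one erased block. If there is none, both parties output fresh uniform bits.
4. In the announced attempt, $\mathsf A$ outputs as $s_0,s_1$ the bits $A_1$ of the two blocks. $\mathsf B$ outputs the number $c$ of the clear block, and as $s$ the bit $B_1$ of that block.

Since $0<\alpha<1$, an attempt qualifies with positive limiting probability. Fix $r$ so that the limiting probability that none qualifies is below $\gamma$. The total number of executions is the constant $K=4\ell kr$.

**Claim 4.5** (Correctness). $\Pr[s\ne s_c]\le2\gamma+o(1)$.

*Proof.* Given that an attempt is announced, an error occurs only if the clear block has pattern $(-1)^{2\ell}$. In the limit this has probability at most $\big(\frac{1-\alpha}{1+\alpha}\big)^{2\ell}\le e^{-4\alpha\ell}\le\gamma$. ∎

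**Claim 4.6** (Security). *In both prediction games of Definition 3.3, every PPT predictor succeeds with probability at most $\frac12+\gamma+o(1)$.*

*Proof.* Consider first a predictor for $c$. Choose a simple function $\rho$ of $\{i\}$ with
$$|\rho|\le1,\qquad\|\rho-Pg\|\le\gamma/K,\qquad\|\rho\|^2<\lambda.$$
In the *ideal world*, each bit $b$ is tossed with mean $\rho_\kappa$ instead of $g_\kappa$.

We move to the ideal world one execution at a time. The messages of $\mathsf B$ in step 3, and its outputs, depend only on the bits $a,b$ and on fresh coins. The other executions can be sampled efficiently. So for each replacement, the predictor's success is decided by a PPT test $\mathsf D(V_i,\omega,b)$, which tosses $a$ by itself.

Let $\mathsf D$ take its coins from a part of $\omega$ that $f,g,\rho$ do not read. Then $d=\mathsf D(\cdot,1)-\mathsf D(\cdot,-1)$ is a simple function of $\{i\}$ with $|d|\le1$. The replacement changes the success probability by
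$$\tfrac12\big|\mathbb E[d_\kappa(g_\kappa-\rho_\kappa)]\big|\ \longrightarrow\ \tfrac12\big|\mathbb E[d\,(Pg-\rho)]\big|\le\frac{\gamma}{2K}.$$
The total change is at most $\gamma/2+o(1)$.

In the ideal world, let $R$ be all of $\mathsf A$'s data in a trial, including the parts of the tapes read by $\rho$. Then $\mathbb E[e\mid R]$ is $A$ times a product of $k$ independent copies of $\rho_\kappa$. For large $\kappa$ its second moment is at most $\lambda^k$. By Fact 3.7 and (1), any two patterns of an attempt induce laws of $\mathsf A$'s data in that attempt that are $\gamma$-close.

Condition on the announced attempt. The other attempts are independent of it, and $c$ is uniform by symmetry. So $c$ is guessed with probability at most $\frac12+\gamma/2$. If no attempt is announced, $c$ is a fresh bit.

For a predictor of $s_{1-c}$, exchange the roles: toss each $a$ with mean a simple approximation of $Qf$. This again costs $\gamma/2+o(1)$. Condition on the announced attempt, on $c$, and on the pattern of the clear block. The two possible patterns of the erased block are equally likely, and they induce $\gamma$-close laws of $\mathsf B$'s data. The messages $A_1A_j=B_1B_je_1e_j$ are the same function of that data in both cases. So $e_1$, and with it $s_{1-c}=e_1B_1$, is guessed with probability at most $\frac12+\gamma/2$. ∎

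*Proof of Lemma 4.2.* By Claims 4.5 and 4.6, Protocol 4.4 is a $\gamma_0$-weak OT on $I$. Apply Theorem 3.4. ∎

## 5 Characterization of Two-Party Private Statistical Analysis

Throughout this section, $M$ is an $\epsilon$-product mechanism in the two-party setting. We write its factors as $a_t(x)b_t(y)$, for $x\in\mathcal X^n$ and $y\in\mathcal Y^n$. Given $\gamma,\epsilon'\in(0,1]$, set
$$L=\ln|\mathcal X\times\mathcal Y|,\qquad \tau=\frac{\gamma}{18ne^{2\epsilon}},\qquad T=\lfloor2L/\tau^2\rfloor.$$

**Theorem 5.1** (Simulating product mechanisms). *There is an $\epsilon'$-DP two-party protocol on*
$$N=O\!\left(\frac{L^2\,(nL+\ln|\mathcal Z|)}{\epsilon'^2\,\tau^6}\right)$$
*records such that, for every distribution $D$ on $\mathcal X\times\mathcal Y$, its output on $D$ is $\gamma$-close to the output of $M$ on $D$.*

This theorem uses no computational assumption. It gives the formal version of Theorem 1.1.

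**Theorem 5.2** (Two parties). *Assume io-OT does not exist, and let $\Pi$ be an $\epsilon$-CDP two-party protocol on $n$ records. There is an $\epsilon'$-DP protocol on $N$ records, with $N$ as above, that solves with probability $p-\gamma$ every task that $\Pi$ solves with probability $p$.*

*Proof.* Take a limit $M$ of $\Pi$. It is $\epsilon$-product by Theorem 4.1, so Theorem 5.1 applies to it. ∎

Theorem 5.1 rests on two lemmas. The first shows that a deviation of $D$ from a hypothesis $H$ is visible through functions sampled using $H$ alone.

**Lemma 5.3** (One-sided queries). *For every distribution $H$ on $\mathcal X\times\mathcal Y$ with full support, there is a finitely supported distribution $J_H$ over pairs of functions $\varphi:\mathcal X\to[0,1]$ and $\psi:\mathcal Y\to[0,1]$ such that, for every distribution $D$,*
$$\operatorname{SD}(p_D,p_H)\le ne^{2\epsilon}\operatorname*{\mathbb E}_{(\varphi,\psi)\gets J_H}\Big[\big\|(D-H)\psi\big\|_1+\big\|(D-H)^{\mathsf T}\varphi\big\|_1\Big].$$

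For a distribution $Q$, define the following functions with values in $[-1,1]$. Their dependence on $H$ is left implicit.
$$w^{\mathsf A}_Q=\operatorname*{\mathbb E}_{J_H}\big[\operatorname{sign}\big((Q-H)\psi\big)\otimes\psi\big],\qquad w^{\mathsf B}_Q=\operatorname*{\mathbb E}_{J_H}\big[\varphi\otimes\operatorname{sign}\big((Q-H)^{\mathsf T}\varphi\big)\big].$$
Applied to $Q$, Lemma 5.3 reads
$$\operatorname{SD}(p_Q,p_H)\le ne^{2\epsilon}\big\langle Q-H,\ w^{\mathsf A}_Q+w^{\mathsf B}_Q\big\rangle. \tag{2}$$

The second lemma shows that the parties need to search only a small set of candidates $Q$.

**Lemma 5.4** (Few witnesses). *For every $H$ with full support there is a set $\mathcal Q_H$ of distributions, with*
$$\ln|\mathcal Q_H|=O\big(L(nL+\ln|\mathcal Z|)/\tau^2\big),$$
*such that the following holds for every $D$. If $\operatorname{SD}(p_D,p_H)>\gamma/2$, then $\langle D-H,w^{\mathsf P}_Q\rangle\ge3\tau$ for some $Q\in\mathcal Q_H$ and some $\mathsf P\in\{\mathsf A,\mathsf B\}$.*

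We use these lemmas in Section 5.1, and prove them in Sections 5.2 and 5.3.

### 5.1 The Simulation Protocol

Let $\theta=\epsilon'/2$ and $\beta=\gamma/(8(T+1))$. Let $q$ be the upper bound on $|\mathcal Q_H|$ from Lemma 5.4, and let
$$N_0=\Big\lceil C\ln\big((q+1)/\beta\big)/(\epsilon'\tau)^2\Big\rceil$$
for a large absolute constant $C$.

**Protocol 5.5** ($\operatorname{Test}_{\mathsf B}(H)$).

*Input:* $N_0$ records $(x_j,y_j)$.

*Operation:*

1. For each $j$, the parties publicly sample $(\varphi_j,\psi_j)\gets J_H$. Party $\mathsf A$ sends $r_j\in\{\pm1\}$ with mean $\theta\varphi_j(x_j)$.
2. Party $\mathsf B$ gives $\bot$ the score $2\tau$, and gives each $Q\in\mathcal Q_H$ the score
$$\frac1{\theta N_0}\sum_j r_j\operatorname{sign}\Big(\big((Q-H)^{\mathsf T}\varphi_j\big)(y_j)\Big)-\langle H,w^{\mathsf B}_Q\rangle.$$
3. Party $\mathsf B$ selects an element of $\mathcal Q_H\cup\{\bot\}$ by the $\epsilon'$-DP exponential mechanism, with $\sigma=2/(\theta N_0)$, and announces it.

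The protocol $\operatorname{Test}_{\mathsf A}(H)$ is symmetric. It uses $\psi_j$ and $w^{\mathsf A}_Q$, and $\mathsf A$ makes the selection.

**Protocol 5.6** (Simulation of $M$).

*Operation:*

1. Let $H$ be uniform on $\mathcal X\times\mathcal Y$.
2. Repeat at most $T+1$ times:
   - Run $\operatorname{Test}_{\mathsf A}(H)$ and $\operatorname{Test}_{\mathsf B}(H)$, each on fresh records.
   - If both return $\bot$, go to step 3.
   - Otherwise, take the first test $\operatorname{Test}_{\mathsf P}$ that returned some $Q$, and set $H\gets\operatorname{Upd}_\tau(H,w_Q^{\mathsf P})$.
3. Publicly sample $t\gets p_H$, and output $z_t$.

**Claim 5.7** (Privacy). *Protocol 5.6 is $\epsilon'$-DP.*

*Proof.* Each record is used in at most one test. There, each of its two parts enters the computation of exactly one message. If that message is a bit $r_j$, its probabilities change by a factor of at most $1/(1-\theta)\le e^{\epsilon'}$. If it is the selection, it is $\epsilon'$-DP by Fact 3.5. Given the preceding transcript, the law of every other message does not depend on that part. ∎

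**Claim 5.8** (Accuracy). *On every $D$, the output of Protocol 5.6 is $\gamma$-close to that of $M$.*

*Proof.* In $\operatorname{Test}_{\mathsf P}$, the score of $Q$ has expectation $\langle D-H,w^{\mathsf P}_Q\rangle$. By Hoeffding's inequality and a union bound, all scores are within $\tau/4$ of their expectations, except with probability $\beta$. By Fact 3.5, the selected score is within $\tau/4$ of the maximum, except with probability $\beta$.

There are at most $2(T+1)$ tests, so all these events hold except with probability $\gamma/2$. When they hold, every test has two properties:

- If it returns $Q\neq\bot$, then $\langle D-H,w_Q^{\mathsf P}\rangle\ge\tau$.
- If it returns $\bot$, then $\langle D-H,w_Q^{\mathsf P}\rangle<3\tau$ for all $Q\in\mathcal Q_H$.

By the first property and Fact 3.6, there are at most $T$ updates. So the loop ends with both tests returning $\bot$. By the second property and Lemma 5.4, the final hypothesis satisfies $\operatorname{SD}(p_D,p_H)\le\gamma/2$. ∎

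*Proof of Theorem 5.1.* Combine Claims 5.7 and 5.8. The protocol uses at most $2(T+1)N_0$ records, which is within the stated bound. ∎

### 5.2 One-Sided Queries Suffice

*Proof of Lemma 5.3.* Fix $t$. For $0\le k\le n$, define the following functions of $(x_{\le k},y_{>k})$:
$$F_k^D=\sum_{y_{\le k}}b_t(y)\prod_{j\le k}D(x_j,y_j),\qquad G_k=\sum_{x_{>k}}a_t(x)\prod_{j>k}H(x_j,y_j).$$
Define $F^H_k$ in the same way as $F^D_k$. Note that $\langle G_k,F_k^H\rangle=p_H(t)$ for every $k$.

**The distribution $J_H$.** A *context* is a tuple $c=(t,k,x_{<k},y_{>k})$ with $1\le k\le n$. Fixing $c$ turns $G_k$ into a function $g_c$ of $x_k$. It turns $F_{k-1}^H$ and $F_{k-1}^D$ into functions $f_c$ and $f'_c$ of $y_k$. Under the same fixing,
$$F_k^H=Hf_c,\qquad F_k^D=Df'_c,\qquad G_{k-1}=H^{\mathsf T}g_c. \tag{3}$$

Let $W(c)=\langle g_c,Hf_c\rangle$. For each $k$, the weights $W(c)$ sum to $\sum_tp_H(t)=1$. The distribution $J_H$ picks $c$ with probability $W(c)/n$ and outputs $(\bar g_c,\bar f_c)$. It does not depend on $D$.

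The function $g_c$ is a positive combination of restrictions of $a_t$ to its $k$-th coordinate. So its maximum is at most $e^\epsilon$ times its minimum, and the same holds for $f_c$. Therefore
$$\max g_c\cdot\max f_c\le e^{2\epsilon}W(c). \tag{4}$$

**The loss.** Define
$$\Lambda_k(t)=\big\langle G_k,\ (F_k^H-F_k^D)_+\big\rangle.$$
We have $\Lambda_0(t)=0$, since $F_0^H=F_0^D=b_t$. We also have $\Lambda_n(t)\ge(p_H(t)-p_D(t))_+$, since $G_n=a_t$. Thus
$$\operatorname{SD}(p_D,p_H)\le\sum_t\Lambda_n(t).$$

**One step.** Fix a context $c$. Let $\Delta=D-H$ and $h=(f_c-f'_c)_+$. Since $f'_c\ge0$, we have $0\le h\le f_c$. Pointwise,
$$Hf_c-Df'_c=-\Delta f_c+D(f_c-f'_c)\le|\Delta f_c|+Dh,$$
and the right side is nonnegative. By (3), the contribution of $c$ to $\Lambda_k(t)$ is
$$
\begin{aligned}
\big\langle g_c,(Hf_c-Df'_c)_+\big\rangle
&\le\langle g_c,|\Delta f_c|\rangle+\langle D^{\mathsf T}g_c,h\rangle\\
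&=\langle g_c,|\Delta f_c|\rangle+\langle\Delta^{\mathsf T}g_c,h\rangle+\langle H^{\mathsf T}g_c,h\rangle\\
&\le\langle g_c,|\Delta f_c|\rangle+\langle|\Delta^{\mathsf T}g_c|,f_c\rangle+\langle H^{\mathsf T}g_c,h\rangle.
\end{aligned}
$$
Again by (3), the last term is exactly the contribution of $c$ to $\Lambda_{k-1}(t)$. By (4), the first two terms sum to at most
$$e^{2\epsilon}W(c)\big(\|\Delta\bar f_c\|_1+\|\Delta^{\mathsf T}\bar g_c\|_1\big).$$
Summing over all contexts, the losses telescope, and
$$\sum_t\Lambda_n(t)\le e^{2\epsilon}\sum_cW(c)\big(\|\Delta\bar f_c\|_1+\|\Delta^{\mathsf T}\bar g_c\|_1\big).$$
This is the claimed bound. ∎

### 5.3 Few Witnesses Suffice

*Proof of Lemma 5.4.* Let $\mathcal R$ be the set of functions $\bar a\otimes\bar b$, where $a$ and $b$ are obtained from $a_t$ and $b_t$ by fixing all records but one. Since $|\mathcal T|\le|\mathcal Z|e^{nL}$, we have $\ln|\mathcal R|=O(nL+\ln|\mathcal Z|)$.

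We first observe that if $|\langle D-Q,w\rangle|\le\tau$ for all $w\in\mathcal R$, then
$$\operatorname{SD}(p_D,p_Q)\le ne^{2\epsilon}\tau. \tag{5}$$
To see this, change the law of one record at a time from $D$ to $Q$. For any values of the other records, the law of $t$ changes in $\ell_1$ norm by at most $\tau\sum_t\max a\cdot\max b$. This is at most $e^{2\epsilon}\tau$, because $\sum_ta(x)b(y)=1$ for any fixed record $(x,y)$.

A *move* from a distribution $Q$ replaces it by $\operatorname{Upd}_\tau(Q,w)$, where
$$w\in\mathcal R\cup(-\mathcal R)\cup\{-w_Q^{\mathsf A},-w_Q^{\mathsf B}\}.$$
Let $\mathcal Q_H$ consist of all distributions reachable from the uniform one in at most $T$ moves. This set does not depend on $D$. Its size is at most $(2|\mathcal R|+3)^T$, as required.

Given $D$, start from the uniform $Q$ and make moves with $\langle D-Q,w\rangle\ge\tau$ for as long as possible. By Fact 3.6, the process stops at some $Q\in\mathcal Q_H$. This $Q$ satisfies (5), and also $\langle Q-D,w_Q^{\mathsf P}\rangle<\tau$ for both $\mathsf P$.

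Suppose that $\langle D-H,w_Q^{\mathsf P}\rangle<3\tau$ for both $\mathsf P$. Then $\langle Q-H,w_Q^{\mathsf P}\rangle<4\tau$ for both. By (2) and (5),
$$\operatorname{SD}(p_D,p_H)\le ne^{2\epsilon}\tau+8ne^{2\epsilon}\tau=\gamma/2.\qquad∎$$

### 5.4 Application: Learning a Hidden Relation

Let $\mathcal X=\mathcal Y=\{0,1\}^d$ with $d\geq2$, and let $\chi_s(x)=(-1)^{s\cdot x}$. For $s\ne0$, let
$$D_s(x,y)=4^{-d}\big(1+\chi_s(x)\chi_s(y)\big).$$
The only valid output on $D_s$ is $s$. The following is the formal version of Corollary 1.2.

**Corollary 5.9.** *There are constants $c,C>0$ such that the following holds for $\epsilon\in(0,1]$ and $Cd/\epsilon\le n\le c\,2^{d/2}$. No $\epsilon$-DP protocol on $n$ records solves the hidden relation task with probability $2/3$. An $\epsilon$-CDP protocol that does so on some infinite set exists if and only if io-OT exists.*

*Proof.* Let $M$ be $\epsilon$-product, and let $H$ be uniform. Then
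$$\|(D_s-H)^{\mathsf T}\varphi\|_1=|\widehat\varphi(s)|,\qquad\|(D_s-H)\psi\|_1=|\widehat\psi(s)|.$$
By Parseval's identity, each has average at most $(2^d-1)^{-1/2}$ over $s\ne0$. The distribution $J_H$ does not depend on $s$. So by Lemma 5.3, the average success probability of $M$ is at most
$$\frac1{2^d-1}+\frac{2ne^{2\epsilon}}{\sqrt{2^d-1}}.$$
This is below $2/3$ when $c$ is small. It rules out $\epsilon$-DP protocols, and by Theorem 4.1 it rules out $\epsilon$-CDP protocols unless io-OT exists.

Conversely, score each nonzero $s'$ by the number of records that satisfy its relation. The true $s$ scores $n$. By Hoeffding's inequality, all other candidates score at most $3n/4$ with high probability. So the exponential mechanism finds $s$ when $n\ge Cd/\epsilon$. Given io-OT, the parties evaluate it securely, with its base rounded down to a rational number. ∎

## 6 Characterization of Many-Party Private Statistical Analysis

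A *statistical query* of tolerance $\tau$ is a function $q:\mathcal X\to[0,1]$. It is answered by an arbitrary number within $\tau$ of $\langle D,q\rangle$.

### 6.1 Simulation by Statistical Queries

The following is the formal version of Theorem 1.3.

**Theorem 6.1** (Many parties). *Assume io-OT does not exist. Let $M$ be a limit of an $\epsilon$-CDP protocol in the many-party setting, and let $\gamma\in(0,1]$. There is an algorithm that makes $\operatorname{poly}(n,e^\epsilon,\ln|\mathcal X|,1/\gamma)$ statistical queries of tolerance $\tau=\gamma/(9ne^\epsilon)$, and whose output on every $D$ is $\gamma$-close to that of $M$.*

Each query can be answered by $\epsilon'$-DP randomized response on polynomially many fresh parties [KLNRS11]. So the algorithm gives a sequentially interactive protocol in the local model.

*Proof.* By Theorem 4.1, $M$ is $\epsilon$-product, so $p_D(t)=\prod_i\langle D,a_{t,i}\rangle$. For any distribution $H$ we have $\langle H,\bar a_{t,i}\rangle\ge e^{-\epsilon}$. Hence
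$$p_D(t)\ge p_H(t)\Big(1-e^\epsilon\sum_i|\langle D-H,\bar a_{t,i}\rangle|\Big). \tag{6}$$

Let $T=\lfloor2\ln|\mathcal X|/\tau^2\rfloor$ and $R=\lceil(3/\gamma)\ln(3(T+1)/\gamma)\rceil$. The algorithm starts with the uniform $H$ and proceeds in stages.

1. Draw $R$ samples $t\gets p_H$, and ask all the queries $\bar a_{t,i}$.
2. If some answer differs from $\langle H,\bar a_{t,i}\rangle$ by more than $2\tau$, take $w=\pm\bar a_{t,i}$ with the sign of that difference. Set $H\gets\operatorname{Upd}_\tau(H,w)$ and begin a new stage.
3. Otherwise, output $z_t$ for a fresh $t\gets p_H$.

Every update has $\langle D-H,w\rangle\geq\tau$. So by Fact 3.6 there are at most $T+1$ stages.

Call $t$ *bad* if $|\langle D-H,\bar a_{t,i}\rangle|>3\tau$ for some $i$. Drawing a bad $t$ forces an update. Except with probability $(T+1)(1-\gamma/3)^R\le\gamma/3$, the bad pseudotranscripts of the final $H$ therefore have $p_H$-mass at most $\gamma/3$. In that case (6) gives
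$$\operatorname{SD}(p_D,p_H)\le\gamma/3+3ne^\epsilon\tau=2\gamma/3.\qquad∎$$

### 6.2 Application: Parities, Counting and One-Bit Inputs

The next three statements make Corollary 1.4 precise. Each assumes that io-OT does not exist.

**Corollary 6.2** (Parities). *Let each record be $(x,\,s\cdot x \bmod 2)$ for a uniform $x\in\{0,1\}^d$. An $n$-party $\epsilon$-CDP protocol finds a uniformly chosen $s$ with probability at most $2^{-d}+ne^\epsilon2^{-d/2}+o(1)$.*

*Proof.* Consider any limit of the protocol. Let $D_s$ be the law of a record, and let $H$ be uniform on $\{0,1\}^{d+1}$. The numbers $\langle D_s-H,\bar a_{t,i}\rangle$ are distinct Fourier coefficients of $\bar a_{t,i}$. So their absolute values have average at most $2^{-d/2}$ over $s$. By (6), the average of $\operatorname{SD}(p_{D_s},p_H)$ is at most $ne^\epsilon2^{-d/2}$. ∎

**Corollary 6.3** (Counting). *Let $n$ parties hold one bit each, and let $k\le n/2$. Suppose the view of every coalition of at most $n-k$ parties is $\epsilon$-CDP in the bit of each party outside it, and that $\mathcal Z\subset\mathbb R$. Then on uniform inputs,*
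$$\mathbb E\Big[\Big(Z-\sum_iU_i\Big)^2\Big]\ge\Big\lfloor\frac nk\Big\rfloor\frac{e^\epsilon}{(1+e^\epsilon)^2}-o(1).$$

*Proof.* Split the parties into $\lfloor n/k\rfloor$ groups of size at least $k$. Treat each group as one party, whose inputs are neighbors if they differ in one bit. Theorem 4.1 applies to the resulting protocol.

Consider any limit, and condition on its pseudotranscript. Then $Z$ is fixed and the groups' inputs are independent. Within a group, the first bit takes each value with probability at least $1/(1+e^\epsilon)$, whatever the other bits are. So each group's sum has variance at least $e^\epsilon/(1+e^\epsilon)^2$, and these variances add. ∎

**Corollary 6.4** (One-bit inputs). *Let $\mathcal X=\{0,1\}$ and $\epsilon>0$. Every limit of an $\epsilon$-CDP protocol is a randomized function of the parties' $\epsilon$-randomized responses.*

*Proof.* Let $\rho_v(u)$ be $e^\epsilon/(1+e^\epsilon)$ if $u=v$, and $1/(1+e^\epsilon)$ otherwise. Each factor $a_{t,i}$ is a nonnegative combination of $\rho_0$ and $\rho_1$. Hence
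$$M(u)(z)=\sum_{v\in\{0,1\}^n}c(v,z)\prod_i\rho_{v_i}(u_i)\qquad\text{with }c\ge0.$$
The functions $\prod_i\rho_{v_i}$ are linearly independent and sum to $1$. Summing over $z$ therefore gives $\sum_zc(v,z)=1$ for every $v$. So $c$ is the required randomized function. ∎

## Conclusion and Open Problems

For statistical tasks, in both settings studied here, a super-polynomial advantage of computational privacy implies infinitely-often OT. Three questions remain.

- Can one obtain standard OT, or allow the number of records to grow with the security parameter?
- Does Theorem 5.1 extend to records split among three or more parties? Theorem 4.1 does, but our proof of Lemma 5.3 uses that there are two sides.
- How much better can a product mechanism be than a protocol? By Theorem 4.1, this bounds the gain available without OT, including for worst-case inputs.

## A Missing Proofs

**Proving Fact 3.6.** Let $H'=\operatorname{Upd}_\tau(H,w)$. By Hoeffding's lemma, $\ln\langle H,e^{\tau w}\rangle\le\tau\langle H,w\rangle+\tau^2/2$. Hence
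$$\operatorname{KL}(D\|H)-\operatorname{KL}(D\|H')=\tau\langle D,w\rangle-\ln\langle H,e^{\tau w}\rangle\ge\tau^2/2.$$
The divergence starts at no more than $\ln|\Omega|$ and stays nonnegative. ∎

**Proving Fact 3.7.** Let $\xi=\mathbb E[e\mid R]$ and $\alpha=\mathbb E[\xi]$, so that $|\alpha|<1$. With respect to the law of $R$, the measure $\mu_{\pm1}$ has density $(1\pm\xi)/(1\pm\alpha)$. The Bhattacharyya coefficient of $\mu_1$ and $\mu_{-1}$ is therefore
$$\frac{\mathbb E\sqrt{1-\xi^2}}{\sqrt{1-\alpha^2}}\ge\mathbb E[1-\xi^2]\ge1-\lambda.$$
This coefficient is multiplicative over independent coordinates. Two distributions with coefficient $\mathrm{BC}$ have statistical distance at most $\sqrt{1-\mathrm{BC}^2}$. So the distance is at most $\sqrt{1-(1-\lambda)^{2r}}\le\sqrt{2r\lambda}$. ∎
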